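\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Fam}{\mathcal{A}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wh}{\widehat}
\newcommand{\mupl}{\widehat\mu^{\mathrm{pl}}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\disc}{\mathrm{disc}}
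\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sp}{Sp}

\title[Refined limit multiplicity with optimal error terms]{Refined Limit Multiplicity for Inner Forms of $\GL_n$, with Optimal Error Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Binder proved a limit multiplicity theorem for unit groups of division algebras in which each automorphic representation of a given conductor is counted once. We extend it to every inner form of $\GL_n$ over a number field, remove the hypothesis of an auxiliary split place, and allow the central character to vary with the conductor. For test functions in the Hecke algebra we determine the exact exponent of the error term, for every inner form, with and without a prescribed central character. For $\GL_n$ with $n\geq 3$ and conductor of norm $N$, the relative error is $O(N^{-1+\epsilon})$, and this is false for $\epsilon=0$.
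\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A limit multiplicity theorem says that, in a growing family of automorphic representations, the components at finitely many fixed places become equidistributed for the Plancherel measure. In the form going back to DeGeorge and Wallach \cite{DW78}, a representation is weighted by the dimension of its space of fixed vectors under a level subgroup. Binder \cite{Bin16} removed this weight for unit groups of division algebras, by counting the representations of exact conductor $\nn$. We prove his theorem for all inner forms of $\GL_n$ and find the true exponent in the rate of convergence.

We first set up the problem. Let $F$ be a number field with ring of integers $\oo$ and ad\`ele ring $\A$. Let $D$ be a central division algebra of dimension $d^2\geq1$ over $F$, and put
$$G=\GL_m(D),\qquad n=md\geq 2 .$$
Let $S$ be any finite set of places containing the infinite places and those at which $D$ ramifies. Then $G(\A^S)=\GL_n(\A^S)$, with standard maximal compact subgroup $\K^S$. Write $G(F_S)^1$ and $G(\A)^1$ for the kernels of $|\Nrd|$. Fix a Haar measure on $G(F_S)^1$, give $\K^S$ volume $1$, and let $V=\vol(G(F)\backslash G(\A)^1)$. By an \emph{automorphic representation} we mean an irreducible subrepresentation of $L^2(G(F)\R_{>0}\backslash G(\A))$.

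Throughout, $\nn$ is an ideal of $\oo$ coprime to $S$, and $N=N(\nn)$ is its norm. The letter $\chi$ denotes either a character of $F^\times\backslash\A^1=F^\times\R_{>0}\backslash\A^\times$, or the symbol $*$, which means that the central character is not prescribed. Let $\Fam(\nn,\chi)$ be the set of automorphic representations $\pi$ with central character $\chi$ such that $\pi^S$ is generic of conductor exactly $\nn$. For $G=\GL_n$ these are the cuspidal representations with the given conductor away from $S$ and the given central character.

Let $K_n(\nn)\leq\K^S$ be the stabilizer of the row vector $(0,\dots,0,1)$ modulo $\nn$. Let $\varphi(\nn)=|(\oo/\nn)^\times|$, and let $\ff^S$ be the conductor of a character $\chi$ away from $S$. Put
$$\psi_*(\nn)=[\K^S:K_n(\nn)],\qquad
\psi_\chi(\nn)=\begin{cases}\psi_*(\nn)/\varphi(\nn)&\ff^S\mid\nn,\\0&\text{otherwise.}\end{cases}$$
Let $\mu_n$ be the multiplicative function with $\mu_n(\pp^i)=(-1)^i\binom ni$, and in both cases put
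$$\psi^{\new}_\chi(\nn)=\sum_{\dd\mid\nn}\mu_n(\nn/\dd)\psi_\chi(\dd).$$
This is the value at $1$ of Binder's test function $e^{\new}$. We have $\psi_*^{\new}(\nn)=N^{n+o(1)}$. For a character $\chi$, the number $\psi^{\new}_\chi(\nn)$ is $N^{n-1+o(1)}$ unless it is zero; Lemma \ref{lem:size} says when that happens. Finally, $\mupl_*$ is the Plancherel measure of $G(F_S)^1$, and $\mupl_\chi$ is the Plancherel measure with central character $\chi_S$.

The closest earlier results are the following.
\begin{itemize}
\item Binder \cite{Bin16} proved that $\Fam(\nn,\chi)$ equidistributes for $\mupl_\chi$ when $m=1$, $\chi$ is fixed, and $S$ contains a place at which $D$ splits. He gives no error term. He also suggested that other forms of $\GL_n$ could be treated with the same test function.
\item Finis, Lapid and M\"uller \cite{FLM15} and Finis and Lapid \cite{FL18,FL17,FL19} proved the weighted limit multiplicity theorem for congruence subgroups of inner forms of $\GL_n$. For subgroups such as $K_n(\nn)$ they save an unspecified power of the level.
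\item Brumley and Mili\'cevi\'c \cite{BM24} sieve to exact conductor for $G=\GL_n$, $S=S_\infty$ and $\chi=*$. They save a small power of $N$, derived from the bounds of Finis and Lapid. Their estimates are uniform in the archimedean parameter, and are restricted to spherical $\pi_\infty$ when $n\geq3$.
\item For holomorphic forms on $\GL_2/\Q$, the size of the error can be read off from the dimension formulas for newspaces \cite{Mar05,Ros24}.
\end{itemize}

Our first theorem is qualitative. The spaces $\mathscr F$ and $\mathscr F_\eta$ of Riemann integrable functions are recalled in Section \ref{sec:2}.

\begin{thm}\label{Thm1}
Let $G$ and $S$ be as above. We have
$$\frac1{V\psi^{\new}_\chi(\nn)}\sum_{\pi\in\Fam(\nn,\chi)}\wh f(\pi_S)\longrightarrow\mupl_\chi(\wh f)\qquad(N\to\infty)$$
in each of the following situations.
\begin{enumerate}[(1)]
\item $\chi=*$ and $\wh f\in\mathscr F$.
\item $\eta$ is a fixed unitary character of $F_S^1$, $\wh f\in\mathscr F_\eta$, and $(\nn,\chi)$ runs over all pairs with $\chi_S=\eta$ and $\psi_\chi^{\new}(\nn)\neq0$.
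\end{enumerate}
\end{thm}

Our main results concern the error term. For $\phi$ in the Hecke algebra $\HH$ of $G(F_S)^1$, write $\wh\phi(\pi_S)=\tr\pi_S(\phi)$ and
$$E(\nn,\chi,\phi)=\sum_{\pi\in\Fam(\nn,\chi)}\wh\phi(\pi_S)-V\psi^{\new}_\chi(\nn)\,\mupl_\chi(\wh\phi).$$
Let $\ell$ be the least prime factor of $n$. Put $\theta_*=n-d$, and for a character $\chi$ put
$$\theta_\chi=\begin{cases}n-d-1&m\geq3,\\ d-\frac12&m=2,\\ n/\ell-1&m=1.\end{cases}$$

\begin{thm}\label{Thm2}
For every $\phi\in\HH$ and $\epsilon>0$,
$$E(\nn,\chi,\phi)\ll N^{\theta_\chi+\epsilon}.$$
The implied constant is independent of $\nn$ and of $\chi$.
\end{thm}

None of these exponents can be lowered.

\begin{thm}\label{Thm3}
Let $\chi$ be $*$ or the trivial character $1$, and let $\pp$ run over the primes outside $S$.
\begin{enumerate}[(1)]
\item Suppose $m\geq2$. Put $\nn=\pp^2$ if $m=2$ and $\chi=1$, and $\nn=\pp$ otherwise. Then $E(\nn,\chi,\phi)\ll N^{\theta_\chi}\log N$ for every $\phi\in\HH$. If $\phi=h*h^*$, where $0\neq h\in\HH$ is nonnegative and bi-$\K_S$-invariant, there is $c>0$ such that
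$$E(\nn,\chi,\phi)\leq-c\,N^{\theta_\chi}\log N$$
for all but finitely many $\pp$.
\item Suppose $m=1$. If $\chi=1$, suppose also that $S$ contains a certain finite set depending only on $D$. Then there is $\phi\in\HH$ for which $E(\pp,\chi,\phi)$ is not $o(N(\pp)^{\theta_\chi})$.
\end{enumerate}
\end{thm}

The test function is fixed in these statements. We do not address the uniformity in $\pi_\infty$ studied in \cite{BM24}, and we claim no rate for general $\wh f\in\mathscr F$.

The proofs use Arthur's trace formula. Two devices come from \cite{Art85,FLM15,FL18}: recovering the geometric side from a truncated integral by polynomial interpolation, and bounding the continuous spectrum by induction on Levi subgroups. To reach the exact exponents, we replace the general group-theoretic estimate used in \cite{FL18,Bin16,BM24} by a count of eigenvectors modulo $\nn$, averaged over boxes in $M_m(D)$. On the spectral side we follow how the conductor and the central character are shared among the factors of a Levi subgroup. The logarithm in Theorem \ref{Thm3} comes from the conductors of Rankin--Selberg $L$-functions.

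Section \ref{sec:2} collects the results that we quote. Section \ref{sec:3} introduces the test functions and disposes of the non-generic representations. Section \ref{sec:4} bounds the geometric side. Theorems \ref{Thm1} and \ref{Thm2} are proved in Section \ref{sec:5}, and Theorem \ref{Thm3} in Section \ref{sec:6}.

\section{Plancherel measure, the trace formula, and other prerequisites}\label{sec:2}

Fix a maximal order $\OO\subset D$, and identify $\OO_\pp$ with $M_d(\oo_\pp)$ for $\pp\notin S$. Let $\K=\K_S\K^S$ be the maximal compact subgroup of $G(\A)$ which is $\GL_m(\OO_v)$ at finite places and standard at infinity. We write $q=N(\pp)$, $\varpi$ for a uniformizer at $\pp$, and $\tau(\nn)$ for the number of divisors of $\nn$.

The Hecke algebra $\HH$ consists of the smooth, compactly supported, bi-$\K_S$-finite functions on $G(F_S)^1$. For a compact set $\Omega$ and a finite set $\TT$ of $\K_S$-types, with idempotent $e_\TT$, let $\HH(\Omega,\TT)$ be the set of $\phi\in\HH$ supported in $\Omega$ with $e_\TT*\phi*e_\TT=\phi$. Let $\|\phi\|_j$ be the $C^j$ norm in the archimedean variables. Implied constants may always depend on $G,S,\Omega,\TT$ and $\epsilon$.

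Write $\pi^{\TT,\nn}$ for the space of vectors in $\pi$ fixed by $e_\TT$ and by $K_n(\nn)$. Let $\Lambda(\pi)$ be $1$ plus the absolute value of the Casimir eigenvalue of $\pi_\infty$. Let $\Delta=1-\sum X_i^2$ be the usual elliptic operator on $G(F_\infty)^1$. For unitary $\pi$, its eigenvalues on $\pi^{\TT,\nn}$ are $\asymp\Lambda(\pi)$.

Give $F^\times\backslash\A^1$ and $\prod_{\pp\notin S}\oo_\pp^\times$ volume $1$. This fixes a Haar measure on $F_S^1$. The Plancherel measures are characterized by
$$\mupl_*(\wh\phi)=\phi(1),\qquad\mupl_\eta(\wh\phi)=\int_{F_S^1}\phi(z)\eta(z)\,dz,$$
and $\mupl_\chi$ means $\mupl_{\chi_S}$. By Fourier inversion, the $\mupl_\eta$ are the fibres of $\mupl_*$ over the dual of $F_S^1$.

\begin{defn}
Let $\mathscr F$ be the space of bounded functions with bounded support on the unitary dual of $G(F_S)^1$ whose restriction to the tempered dual is continuous $\mupl_*$-almost everywhere. Define $\mathscr F_\eta$ in the same way, using the representations with central character $\eta$ and the measure $\mupl_\eta$.
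\end{defn}

\begin{thm}[Sauvageot]\label{thm:Sau}
Given $\wh f\in\mathscr F$ and $\epsilon>0$, there are $\phi_1,\phi_2\in\HH$ with $|\wh f-\wh\phi_1|\leq\wh\phi_2$ on the unitary dual and $\mupl_*(\wh\phi_2)<\epsilon$.
\end{thm}

See \cite{Sau97} and \cite[Theorem 2.1]{FLM15}. A gap in the original proof was repaired by Takanashi \cite{Tak25}.

\begin{thm}[\cite{MW89,Bad08,BR10}]\label{thm:JL}
The discrete spectrum of $G$ has multiplicity one. Each automorphic representation $\pi$ transfers to a discrete automorphic representation $\Sp(\Pi,k)$ of $\GL_n$, where $k=k(\pi)$ divides $n$ and $\Pi$ is unitary cuspidal on $\GL_{n/k}$. The transfer preserves the components at split places and the infinitesimal character. If $\pp\notin S$ and $\Pi_\pp=\delta_1\times\dots\times\delta_a$ with each $\delta_i$ essentially square-integrable, then $\pi_\pp$ is the product $u(\delta_1,k)\times\dots\times u(\delta_a,k)$ of Speh representations. In particular, $\pi^S$ is generic if and only if $k=1$.
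\end{thm}

We turn to the trace formula. We let Arthur's truncation parameter run along the line $T_0+T\varrho$, $T\in\R$. Here $T_0$ is Arthur's distinguished point, and every simple root takes the value $1$ on $\varrho$. The truncated trace $J^T(f)$ is then a polynomial in $T$ of degree less than $m$, and the trace formula expands $J(f)=J^0(f)$. Let $F(x,T)$ be the characteristic function of the truncated Siegel domain in $G(F)\backslash G(\A)^1$. The complement of this domain has volume $O(e^{-T/2})$.

\begin{thm}[Arthur]\label{thm:Arthur}
There are $A,j\geq0$ with the following property. Let $f\in C_c^\infty(G(\A)^1)$ be supported in a fixed compact set and bi-invariant under the principal congruence subgroup of level $\mathfrak m$. For $T$ larger than a constant depending on the compact set,
$$J^T(f)-\int_{G(F)\backslash G(\A)^1}F(x,T)\sum_{\gamma\in G(F)}f(x^{-1}\gamma x)\,dx\ll\|f\|_j\,N(\mathfrak m)^Ae^{-T/2}.$$
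\end{thm}

This is the variant of \cite[Theorem 3.1]{Art85} used in \cite[\S3]{FLM15} and \cite[\S3]{FL18}. The level enters Arthur's proof only through the lattice in a Poisson summation, which gives the polynomial dependence.

A standard Levi subgroup of $G$ has the form $M=\prod_{i=1}^k\GL_{m_i}(D)$; we put $n_i=m_id$. Let $\sigma=\sigma_1\otimes\dots\otimes\sigma_k$ run over products of automorphic representations of the factors. Write $I(\sigma,\lambda)$ for the induced representations, $I(\sigma)=I(\sigma,0)$, and $\Lambda(\sigma)=\prod\Lambda(\sigma_i)$.

\begin{thm}[Finis--Lapid--M\"uller, Finis--Lapid]\label{thm:spec}
There is an absolutely convergent expansion
$$J(f)=\tr R_{\disc}(f)+\sum_{M\neq G}\sum_\sigma J_{M,\sigma}(f),$$
with $M$ taken up to conjugacy. The term $J_{M,\sigma}(f)$ depends linearly on the operators $I(\sigma,\lambda,f)$, $\lambda\in i(\mathfrak a_M^G)^*$. For every $B$ there is $j$ such that, for $\phi\in\HH(\Omega,\TT)$,
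\begin{equation}\label{eq:JM}
J_{M,\sigma}(\phi\otimes e_{K_n(\nn)})\ll_B\|\phi\|_j(\log2N)^{k-1}\Lambda(\sigma)^{-B}\dim I(\sigma)^{\TT,\nn}.
\end{equation}
\end{thm}

\begin{proof}
The expansion is that of \cite{FLM11}. There $J_{M,\sigma}(f)$ is a fixed linear combination of integrals of $\tr(\mathcal D(\lambda)I(\sigma,\lambda,f))$ over spaces $i\R^r$ with $r<k$. The operator $\mathcal D(\lambda)$ is a product of unitary intertwining operators and of $r$ logarithmic derivatives of rank one intertwining operators, one in each coordinate.

Inner forms of $\GL_n$ have property (TWN+) by \cite{FL17} and property (BD) by \cite{FL19}. By \cite[\S5]{FLM15}, the norm of each logarithmic derivative on $I(\sigma)^{\TT,\nn}$ therefore has integral $O(\log(2N\Lambda(\sigma)))$ against $(1+t^2)^{-1}dt$. Applying powers of $\Delta$ to $\phi$ gives
$$\|I(\sigma,\lambda,\phi\otimes e_{K_n(\nn)})\|\ll\|\phi\|_{2j}\Big(\sum_i\Lambda(\sigma_i)+|\lambda|^2\Big)^{-j}.$$
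Bounding the trace by the dimension times the norm, as in \cite[\S7]{FLM15}, gives \eqref{eq:JM}.
\end{proof}

\section{The test functions}\label{sec:3}

For a representation $\pi$ of $\GL_a(F_\pp)$ of finite length, put
$$H(\pi)=\sum_{r\geq0}\dim\pi^{K_a(\pp^r)}\,t^r .$$
This series is additive in exact sequences and unchanged by unramified twists.

\begin{thm}[\cite{JPSS81,Ree91}]\label{thm:Reeder}
If $\pi$ is irreducible and generic with conductor exponent $c(\pi)$, then $H(\pi)=t^{c(\pi)}(1-t)^{-a}$.
\end{thm}

Multiplying by $(1-t)^n$ gives Binder's sieve \cite[\S3]{Bin16}: for generic $\pi^S$,
\begin{equation}\label{eq:sieve}
\sum_{\dd\mid\nn}\mu_n(\nn/\dd)\dim(\pi^S)^{K_n(\dd)}=\begin{cases}1&\pi^S\text{ has conductor }\nn,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{lem:Mackey}
Let $\pi_i$ be a representation of $\GL_{a_i}(F_\pp)$, $i=1,2$. There is an isomorphism
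$$(\pi_1\times\pi_2)^{K_{a_1+a_2}(\pp^r)}\cong\bigoplus_{r_1+r_2=r}\pi_1^{K_{a_1}(\pp^{r_1})}\otimes\pi_2^{K_{a_2}(\pp^{r_2})},$$
natural for $\GL_{a_i}(\oo_\pp)$-equivariant maps. In particular $H(\pi_1\times\pi_2)=H(\pi_1)H(\pi_2)$.
\end{lem}

\begin{proof}
The integral points of the parabolic subgroup act on primitive row vectors modulo $\pp^r$ by $(v_1,v_2)\mapsto(v_1A,\,v_1B+v_2C)$. The orbits are represented by $(\varpi^{r_2}e,e)$ for $0\leq r_2\leq r$, where $e=(0,\dots,0,1)$. The stabilizer of this vector has image $K_{a_1}(\pp^{r-r_2})\times K_{a_2}(\pp^{r_2})$ in the Levi quotient. Now apply Mackey's formula.
\end{proof}

The next lemma takes the place of Binder's hypothesis on a split place. Its vanishing statement also follows from the newform theory of Atobe, Kondo and Yasuda \cite{AKY22}.

\begin{lem}\label{lem:nongen}
Let $\pi$ be automorphic, $k=k(\pi)$, and $\pp\notin S$. If $\pi_\pp$ is unramified then $H(\pi_\pp)=(1-t)^{-n/k}$. If $\pi_\pp$ is ramified and $k\geq2$ then $H(\pi_\pp)=0$.
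\end{lem}

\begin{proof}
If $\delta$ is an unramified character of $F_\pp^\times$, then $u(\delta,k)=\delta\circ\det$ has $H=(1-t)^{-1}$. By Theorem \ref{thm:JL} and Lemma \ref{lem:Mackey}, it suffices to show that $H(u(\delta,k))=0$ for every other $\delta$ when $k\geq2$.

Write $\delta=\delta(\rho,l)$, attached to a segment of length $l$ of twists of a supercuspidal representation $\rho$ of $\GL_a(F_\pp)$. Tadi\'c's determinantal formula \cite{Tad95,LM14} gives
$$H(u(\delta,k))=\det\big(H_{l+j-i}\big)_{1\leq i,j\leq k},$$
where $H_b=H(\delta(\rho,b))$ for $b\geq1$, $H_0=1$, and $H_b=0$ for $b<0$. If $\rho$ is not an unramified character, Theorem \ref{thm:Reeder} gives $H_b=(t^{c(\rho)}(1-t)^{-a})^b$ for all $b\geq0$. If it is, then $l\geq2$ and $H_b=t^{b-1}(1-t)^{-b}$ for all $b\geq1$. In both cases the first two rows of the matrix are proportional.
\end{proof}

\begin{defn}
Fix $\rho_Z\in C_c(\A^1)$ with $\sum_{\xi\in F^\times}\rho_Z(\xi z)=1$ for all $z$. For $\phi\in\HH$ and a character $\chi$, put
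$$f_{\nn,*}=\phi\otimes e_{K_n(\nn)},\qquad f_{\nn,\chi}(g)=\int_{\A^1}\rho_Z(z)\chi(z)f_{\nn,*}(zg)\,dz.$$
\end{defn}

These functions are supported in a fixed compact subset of $G(\A)^1$, and $\|f_{\nn,\chi}\|_j\ll N^n\|\phi\|_j$ uniformly in $\chi$. Suppose $\pi$ has a central character $\omega$ trivial on $F^\times$. Then $\pi(f_{\nn,\chi})=\pi(f_{\nn,*})$ if $\omega=\chi$, and $\pi(f_{\nn,\chi})=0$ otherwise.

\begin{lem}\label{lem:size}
We have $\psi^{\new}_*(\nn)=N^{n+o(1)}$. Let $\chi$ be a character with $\ff^S\mid\nn$. If $n=2$ and some prime of norm $2$ divides $\ff^S$ and divides $\nn/\ff^S$ exactly once, then $\psi_\chi^{\new}(\nn)=0$. In all other cases $\psi^{\new}_\chi(\nn)=N^{n-1+o(1)}$, uniformly in $\chi$.
\end{lem}

\begin{proof}
The factor of $\psi^{\new}_\chi(\nn)/\psi_\chi(\nn)$ at $\pp^r\,\|\,\nn$ is an alternating sum with first term $1$. The ratio of consecutive terms has absolute value at most $n/(q^n-1)$ if $\chi=*$, and at most $nq^{1-n}$ otherwise. This is at most $3/4$, so that the factor lies in $[1/4,1]$, unless $\chi\neq*$ and $n=q=2$.

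In that case let $f=c(\chi_\pp)$. The factor is $1$ if $r=f$. If $f=0$ it is $1/3$, $1/6$, $1/4$ for $r=1$, $r=2$, $r\geq3$. If $f>0$ it is $0$ for $r=f+1$ and $1/4$ for $r\geq f+2$.
\end{proof}

For classical modular forms this exceptional case appears in \cite{Ros24}. It also has to be excluded from the fixed-central-character theorem of \cite{Bin16}.

\section{Bounds for the geometric side}\label{sec:4}

Put
$$P_{\nn,\chi}(T)=J^T(f_{\nn,\chi})-V\psi_\chi(\nn)\mupl_\chi(\wh\phi).$$
This section proves the following estimate.

\begin{prop}\label{prop:geom}
There is $j$ such that $P_{\nn,\chi}(0)\ll\|\phi\|_jN^{\theta_\chi+\epsilon}$ for all $\phi\in\HH(\Omega,\TT)$, $\nn$ and $\chi$.
\end{prop}

\subsection{Counting eigenvectors}
For $g\in\K^S$, let $\Theta_\nn(g)$ be the number of primitive $v\in(\oo/\nn)^n$ with $vg=v$. Let $\Theta'_\nn(g)$ be $\varphi(\nn)^{-1}$ times the number of primitive $v$ such that $vg$ is a multiple of $v$. Extend both functions by zero to $G(\A^S)$. Then $\Theta_\nn$ is the average of the $\K^S$-conjugates of $e_{K_n(\nn)}$, and $\Theta'_\nn$ is the average of the translates of $\Theta_\nn$ by the centre of $\K^S$.

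Eigenvalues, ranks and characteristic polynomials of elements of $M_m(D)$ are those of the corresponding $n\times n$ matrices.

\begin{lem}\label{lem:ss}
Suppose every eigenvalue of $\gamma\in G(F)$ has multiplicity at most $\beta$. Let $g\in\K^S$ be a scalar multiple of a conjugate of $\gamma$. Then
$$\Theta_\nn(g)\leq\varphi(\nn)\Theta'_\nn(g)\ll N^{\beta+\epsilon},$$
with a constant depending only on $\epsilon$ and the characteristic polynomial of $\gamma$.
\end{lem}

\begin{proof}
Let $\pp^r\,\|\,\nn$. Let $\mathfrak O$ be the ring of integers of a finite extension of $F_\pp$ containing the distinct eigenvalues $\alpha_i$ of $g_\pp$. Let $\beta_i$ be their multiplicities, and put $Q_j(x)=\prod_{i\neq j}(x-\alpha_i)^{\beta_i}$. Let $c\geq0$ be minimal with $\pp^c\subset Q_j(\alpha_j)\mathfrak O$ for all $j$. The $\alpha_i$ are units, so $c$ depends only on their ratios. It is therefore determined by $\pp$ and the characteristic polynomial of $\gamma$, and is zero for almost all $\pp$.

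It suffices to show that there are at most $nq^{r\beta+cn}$ eigenvectors modulo $\pp^r$, and we may assume $r\geq c$. Suppose $vg\equiv\lambda v$, and let $\alpha_j$ be an eigenvalue nearest to $\lambda$. Then $Q_j(\lambda)$ divides $Q_j(\alpha_j)$. The vector $vQ_j(g)$ lies in the generalized eigenspace $E_j$, and is congruent to $Q_j(\lambda)v$ modulo $\pp^r$. Hence
$$v\in(E_j\cap\mathfrak O^n)+\pp^{r-c}\mathfrak O^n .$$
The direct summand $E_j\cap\mathfrak O^n$ projects isomorphically onto some set of $\beta_j$ coordinates. These coordinates of $v$ determine $v$ modulo $\pp^{r-c}$, which gives the bound.
\end{proof}

Suppose $\gamma$ has at least two eigenvalues. An eigenvalue in $F$ has multiplicity divisible by $d$, and an eigenvalue outside $F$ has multiplicity at most $n/2$. So we may take $\beta=n-d$ if $m\geq2$. If $m=1$, every eigenvalue has multiplicity $n/[F(\gamma):F]$, and we may take $\beta=n/\ell$.

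For unipotent elements there is no such pointwise bound, and we have to average. For $y\in\OO$, put
$$\kappa(y)=\#\{w\in(\oo/\nn)^d:wy=0\}.$$

\begin{lem}\label{lem:unip}
Let $X=(X_{ij})\in M_m(\OO)$ and $i\neq j$. Consider the equation $wX=\lambda w$ in $w\in(\oo/\nn)^n$ and $\lambda\in\oo/\nn$.
\begin{enumerate}[(1)]
\item For each $\lambda$ there are at most $N^{n-d}\kappa(X_{ij})$ solutions $w$.
\item If $m\geq3$, there are at most $\tau(\nn)N^{n-d}\kappa(X_{ij})$ solutions $(w,\lambda)$ in all.
\end{enumerate}
\end{lem}

\begin{proof}
Split $w$ into blocks $w_1,\dots,w_m$ of length $d$. Once $\lambda$ and the blocks other than $w_i$ are fixed, the $j$th block of the equation prescribes $w_iX_{ij}$. This proves (1).

For (2), choose one coordinate $x$ of $w$ outside the blocks $i$ and $j$. Fix the $n-d-1$ coordinates other than $w_i$ and $x$. For each $\lambda$, the $j$th block and the $x$-coordinate of the equation form a linear system in $(w_i,x)$. It has at most as many solutions as its homogeneous part, which has the form
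$$w_iX_{ij}+xb_1=0,\qquad w_ib_2+x(b_3-\lambda)=0$$
with $b_1,b_2,b_3$ depending only on $X$. We count the triples $(x,w_i,\lambda)$ solving this system. Given $x$, there are at most $\kappa(X_{ij})$ choices of $w_i$, and then at most $|\mathrm{Ann}(x)|$ choices of $\lambda$. Finally, $\sum_{x\in\oo/\nn}|\mathrm{Ann}(x)|\leq\tau(\nn)N$.
\end{proof}

Let $\nu=\dim_\Q D$, and let $\|\cdot\|$ be the sup norm for a $\Z$-basis of $\OO$.

\begin{lem}\label{lem:avg}
For all $R>0$, we have $\sum_{0\neq y\in\OO,\ \|y\|\leq R}\kappa(y)\ll\tau(\nn)R^\nu$.
\end{lem}

\begin{proof}
Let $\dd\mid\nn$. At most $N(\dd)^d$ vectors $w\in(\oo/\nn)^d$ have annihilator $\dd$ in $\oo$. For each of them, $I_w=\{y\in\OO:wy=0\}$ is a right ideal of index $N(\dd)^d$. Let $0\neq y\in I_w$. Since $D$ is a division algebra, $y\OO$ has finite index in $\OO$, and
$$\|y\|^\nu\gg[\OO:y\OO]\geq N(\dd)^d .$$
By a packing argument, $I_w$ has $O(R^\nu N(\dd)^{-d})$ nonzero points of norm at most $R$. Now sum over $w$ and $\dd$.
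\end{proof}

\subsection{The truncated integral}
The domain defined by $F(x,T)$ is right $\K$-invariant, so in Theorem \ref{thm:Arthur} we may average the integrand over $\K^S$. Put
\begin{align*}
k_{\nn,*}(x)&=\sum_{1\neq\gamma\in G(F)}(\phi\otimes\Theta_\nn)(x^{-1}\gamma x),\\
k_{\nn,\chi}(x)&=\sum_{1\neq\gamma\in G(F)/F^\times}\int_{\A^1}\chi(z)(\phi\otimes\Theta_\nn)(zx^{-1}\gamma x)\,dz .
\end{align*}
In both cases the omitted term $\gamma=1$ equals $\psi_\chi(\nn)\mupl_\chi(\wh\phi)$. A polynomial of degree less than $m$ has vanishing $m$th differences. Theorem \ref{thm:Arthur} therefore gives a constant $A_1$ such that, for every $L\geq A_1\log2N$,
\begin{equation}\label{eq:interp}
P_{\nn,\chi}(0)=\sum_{i=1}^m(-1)^{i-1}\binom mi\int F(x,iL)k_{\nn,\chi}(x)\,dx+O(\|\phi\|_jN^{-1}).
\end{equation}

Let $A^+$ be the set of $a=\diag(a_1,\dots,a_m)\in G(F_\infty)$ with real $a_1\geq\dots\geq a_m>0$ of product $1$. Put $\delta_0(a)=\prod_{i<j}(a_i/a_j)^\nu$. Integration over a truncated Siegel set shows that, for a fixed compact set $C\subset G(\A)^1$ and any left $G(F)$-invariant function $k$,
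\begin{equation}\label{eq:Siegel}
\int F(x,T)|k(x)|\,dx\ll(1+T)^{m-1}\sup_{a\in A^+,\,c\in C}\delta_0(a)^{-1}|k(ac)|.
\end{equation}
For a large constant $R$, define the box
$$\BB(a)=\{X\in M_m(\OO):\|X_{ij}\|\leq R_{ij}\},\qquad R_{ij}=R\max(1,a_i/a_j).$$
It has $\asymp\prod_{i,j}R_{ij}^\nu\asymp\delta_0(a)$ elements.

Suppose $\gamma$ contributes to $k_{\nn,\chi}(ac)$. If $\chi\neq*$, we choose a suitable representative modulo $F^\times$, which we take to be unipotent when $\gamma$ has only one eigenvalue. Then $a^{-1}\gamma a$ lies in a fixed compact subset of $G(\A)$. So the characteristic polynomial of $\gamma$ lies in a fixed finite set. Moreover, there are a fixed integer $b\geq1$ and a fixed $R$ such that
\begin{equation}\label{eq:box}
b(\gamma-\xi)\in\BB(a)\quad\text{whenever $\xi\in F$ is $0$, $1$, or an eigenvalue of }\gamma .
\end{equation}
In particular, $O(\delta_0(a))$ elements $\gamma$ contribute. We may assume that $b=b_0^2$, where $b_0c$ and $b_0c^{-1}$ are integral outside $S$ for all $c\in C$.

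\begin{proof}[Proof of Proposition \ref{prop:geom}]
By \eqref{eq:interp} and \eqref{eq:Siegel}, it suffices to show that
$$k_{\nn,\chi}(ac)\ll\|\phi\|_0N^{\theta_\chi+\epsilon}\delta_0(a).$$
If $\chi=*$, the term of $\gamma$ is $O(\|\phi\|_0\Theta_\nn(g))$, where $g=(c^{-1}\gamma c)^S\in\K^S$. Otherwise it is $O(\|\phi\|_0\Theta'_\nn(g))$, where $g\in\K^S$ is a scalar multiple of $(c^{-1}\gamma c)^S$.

Suppose $\chi=*$ and $1$ is not an eigenvalue of $\gamma$. If $\Theta_\nn(g)\neq0$ then $\nn$ divides $\Nrd(\gamma-1)$ outside $S$, so $N$ and $\Theta_\nn(g)$ are bounded. This covers all $\gamma$ when $\chi=*$ and $m=1$. In the other cases, Lemma \ref{lem:ss} gives the required bound for every $\gamma$ with at least two eigenvalues.

There remain the unipotent $\gamma\neq1$, which exist only for $m\geq2$. Taking determinants, we see that we may take $g=(c^{-1}\gamma c)^S$. The matrix $X=b(\gamma-1)\in\BB(a)$ is nonzero and nilpotent, so $X_{ij}\neq0$ for some $i\neq j$. If $v(g-1)=\lambda v$ modulo $\nn$, then $w=v\,b_0c^{-1}$ satisfies $wX=b\lambda w$. The map $(v,\lambda)\mapsto(w,b\lambda)$ has fibres of bounded size. If $m=2$ then $(g-1)^2=0$, so $\lambda^2=0$ for primitive $v$, which leaves at most $N^{1/2}$ values of $\lambda$. Lemma \ref{lem:unip} now gives
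$$\Theta_\nn(g)\ll N^{n-d}\kappa(X_{ij}),\qquad\Theta'_\nn(g)\ll N^{\theta_1+\epsilon}\kappa(X_{ij}),$$
where $\theta_1$ is the value of $\theta_\chi$ for characters $\chi$. Sum over $X_{ij}\neq0$ by Lemma \ref{lem:avg}, and trivially over the other entries of $X$. We obtain
\begin{equation}\label{eq:unipavg}
\sum_{\gamma}\Theta_\nn(g)\ll\tau(\nn)N^{n-d}\delta_0(a),\qquad\sum_{\gamma}\Theta'_\nn(g)\ll N^{\theta_1+\epsilon}\delta_0(a),
\end{equation}
where the sums run over the contributing unipotent $\gamma\neq1$.
\end{proof}

\section{Proof of the refined limit multiplicity theorems}\label{sec:5}

For a character $\omega$ of $F^\times\backslash\A^1$, let $|\omega|$ be the norm of its differential at infinity. Fix an open subgroup $U$ of the product of the $\oo_v^\times$ over finite $v\in S$. Let $\mathcal X(\dd)$ be the group of $\omega$ that are trivial on $U$ and whose conductor away from $S$ divides $\dd$. The group $\mathcal X(\oo)$ has index at most $\varphi(\dd)$ in $\mathcal X(\dd)$, and the differential maps it onto a lattice with finite kernel. Hence, for $B_0=[F:\Q]+1$ and every coset $Y$ of $\mathcal X(\dd)$,
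\begin{equation}\label{eq:chars}
\sum_{\omega\in Y}(1+|\omega|)^{-B_0}\ll\varphi(\dd).
\end{equation}

We first treat the weighted count.

\begin{prop}\label{prop:weighted}
There are $j$ and $B$ such that the following hold uniformly in $\nn$, $\chi$ and $\omega$.
\begin{enumerate}[(1)]
\item For $\phi\in\HH(\Omega,\TT)$,
$$\tr R_{\disc}(f_{\nn,\chi})=V\psi_\chi(\nn)\mupl_\chi(\wh\phi)+O(\|\phi\|_jN^{\theta_\chi+\epsilon}).$$
\item Summing over automorphic $\pi$ with central character $\omega$, we have
$$\sum_\pi\Lambda(\pi)^{-B}\dim\pi^{\TT,\nn}\ll(1+|\omega|)^{-B_0}\frac{N^n}{\varphi(\nn)}.$$
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $m$, noting that (2) is trivial for $\GL_1/F$.

For (1), we apply Proposition \ref{prop:geom} and Theorem \ref{thm:spec}. It remains to show, for $M\neq G$ and large $B'$, that
$$\Sigma_M:=\sum_\sigma\Lambda(\sigma)^{-B'}\dim I(\sigma)^{\TT,\nn}\ll N^{\theta_\chi+\epsilon}.$$
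Here the central characters $\omega_i$ of the $\sigma_i$ are subject to $\prod\omega_i=\chi$ if $\chi\neq*$. By Frobenius reciprocity at $S$ and Lemma \ref{lem:Mackey} elsewhere, there are finite sets of types $\TT_i$ with
$$\dim I(\sigma)^{\TT,\nn}\ll\sum_{\nn_1\cdots\nn_k=\nn}\ \prod_i\dim\sigma_i^{\TT_i,\nn_i}.$$
Take $U$ to act trivially on these types, and write $N_i=N(\nn_i)$. Statement (2) for the factors of $M$ gives
\begin{equation}\label{eq:SigmaM}
\Sigma_M\ll\sum_{\nn_1\cdots\nn_k=\nn}\ \sum_{\omega_i\in\mathcal X(\nn_i)}\ \prod_i(1+|\omega_i|)^{-B_0}\frac{N_i^{n_i}}{\varphi(\nn_i)},
\end{equation}
with the same condition on $\prod\omega_i$. There are $O(N^\epsilon)$ factorizations of $\nn$. We bound the inner sum by means of \eqref{eq:chars}.
\begin{itemize}
\item If $\chi=*$, it is $\ll\prod N_i^{n_i}\leq N^{n-d}$.
\item Suppose $\chi\neq*$ and $m\geq3$. Let $n_1$ be the largest $n_i$. As $\omega_1$ is determined by the other $\omega_i$, the sum is $\ll N^\epsilon N_1^{n_1-1}\prod_{i\geq2}N_i^{n_i}$. Since $n_1\leq n-d$ and $n_i\leq n/2<n-d$ for $i\geq2$, this is at most $N^{n-d-1+\epsilon}$.
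\item Suppose $\chi\neq*$ and $m=2$. Two solutions of $\omega_1\omega_2=\chi$ differ by an element of $\mathcal X(\dd)$, where $\dd=\gcd(\nn_1,\nn_2)$. The sum is thus $\ll N^{d-1+\epsilon}N(\dd)\leq N^{d-1/2+\epsilon}$.
\end{itemize}
This proves (1).

For (2), we use a parametrix of $\Delta$ (see \cite[\S4]{Art78}). For large $l$ there are $g_1,g_2\in C_c^j(G(F_\infty)^1)$ such that $g_1*\Delta^l+g_2$ is the Dirac distribution. At the finite places of $S$, tensor them with the idempotent of an open subgroup acting trivially on $\TT$. Put
$$\phi=e_\TT*(g_1^**g_1+g_2^**g_2)*e_\TT .$$
A unit eigenvector $v\in\pi^{\TT,\nn}$ of $\Delta$ satisfies $1\ll\Lambda(\pi)^l\|\pi(g_1)v\|+\|\pi(g_2)v\|$. Therefore
$$\tr\pi(f_{\nn,*})\gg\Lambda(\pi)^{-2l}\dim\pi^{\TT,\nn}.$$
Replace the $g_i$ by smooth approximations bounded in $C^j$, apply (1) with $\chi=\omega$, and use Fatou's lemma. Since $\theta_\omega<n-1$, we get $\sum_\pi\Lambda(\pi)^{-2l}\dim\pi^{\TT,\nn}\ll N^n/\varphi(\nn)$. Finally, $1+|\omega|\ll\Lambda(\pi)$ whenever $\pi^{\TT,\nn}\neq0$, so $B=2l+B_0$ suffices.
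\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Consider $\sum_{\dd\mid\nn}\mu_n(\nn/\dd)\tr R_{\disc}(f_{\dd,\chi})$. By \eqref{eq:sieve} and multiplicity one, the $\pi$ with $\pi^S$ generic contribute exactly $\sum_{\pi\in\Fam(\nn,\chi)}\wh\phi(\pi_S)$.

By Lemma \ref{lem:nongen}, any other contributing $\pi$ is unramified outside $S$. Its weight is a product, over $\pp\mid\nn$, of coefficients of $(1-t)^{n-n/k(\pi)}$. The sum of $|\wh\phi(\pi_S)|$ over all $\pi$ unramified outside $S$ converges, by Proposition \ref{prop:weighted}(2) and \eqref{eq:chars}. Hence
\begin{equation}\label{eq:E}
E(\nn,\chi,\phi)=\sum_{\dd\mid\nn}\mu_n(\nn/\dd)\Big(\tr R_{\disc}(f_{\dd,\chi})-V\psi_\chi(\dd)\mupl_\chi(\wh\phi)\Big)+O_\phi(\tau(\nn)^n).
\end{equation}
Since $\sum_{\dd\mid\nn}|\mu_n(\dd)|\leq\tau(\nn)^n\ll N^\epsilon$, the theorem follows from Proposition \ref{prop:weighted}(1).
\end{proof}

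\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $\wh\mu_{\nn,\chi}$ be the positive measure on the left side. By Theorem \ref{Thm2} and Lemma \ref{lem:size}, $\wh\mu_{\nn,\chi}(\wh\phi)\to\mupl_\chi(\wh\phi)$ for all $\phi\in\HH$.

In general, suppose that positive measures $\mu_i$ converge on every $\wh\phi$ to a measure $\mu\leq c\mupl_*$. With the notation of Theorem \ref{thm:Sau},
$$\limsup_i|\mu_i(\wh f)-\mu(\wh f)|\leq2\mu(\wh\phi_2)<2c\epsilon .$$
So the convergence extends to $\mathscr F$. This proves (1).

For (2) we spread the measures out by twisting; compare \cite[\S2]{FL18}. Let $\mathcal U$ be a small ball about $0$ in $\R^S/\R(1,\dots,1)$. To $x\in\mathcal U$ attach the character $\alpha_x=\prod_{v\in S}|\Nrd|_v^{ix_v}$ of $G(F_S)^1$. For $\pi$ with central character $\eta$, the map $(\pi,x)\mapsto\pi\otimes\alpha_x$ is a homeomorphism onto an open subset of the unitary dual. It carries $\mupl_\eta\times dx$ to a constant multiple of the restriction of $\mupl_*$. Multiplication by $\int_{\mathcal U}\alpha_x\,dx$ preserves $\HH$, so $\wh\mu_{\nn,\chi}\times dx$ converges to $\mupl_\eta\times dx$ on every $\wh\phi$. Now apply the previous paragraph to $\wh f\otimes\one_{\mathcal U}\in\mathscr F$.
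\end{proof}

\section{Optimality of the exponents}\label{sec:6}

Until \S\ref{sec:m1}, assume $m\geq2$ and let $\chi$ and $\nn$ be as in Theorem \ref{Thm3}(1). Write $\theta=\theta_\chi$, take $q$ large, and allow constants to depend on $\phi$. Since $\theta>0$, the proper divisors of $\nn$ contribute $O(N^\theta)$ to \eqref{eq:E}. Therefore
\begin{equation}\label{eq:E2}
E(\nn,\chi,\phi)=P_{\nn,\chi}(0)-\sum_{M\neq G}\sum_\sigma J_{M,\sigma}(f_{\nn,\chi})+O(N^\theta).
\end{equation}

\subsection{The geometric side}
Below, $\varepsilon_0$ denotes a small positive constant depending only on $G$. For a matrix $X$ over $\OO$, let $\rk_\pp X$ be the rank of its reduction modulo $\pp$. Recall that $\rk X$ is a multiple of $d$.

\begin{lem}\label{lem:drop}
Let $k\leq m$. In any box $\{X\in M_k(\OO):\|X_{ij}\|\leq R_{ij}\}$ with all $R_{ij}\geq1$, the proportion of $X$ with $\rk_\pp X<\rk X$ is $O(q^{-\varepsilon_0})$.
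\end{lem}

\begin{proof}
Split $D$ over a fixed number field, and let $\mathfrak P\mid\pp$ be a prime of that field, of residue characteristic $p$. The minors of $X$ are fixed polynomials in its integer coordinates. For large $p$, the rank drops only if some nonzero minor vanishes modulo $\mathfrak P$.

Fix a minor and a small $\varepsilon>0$. Fix the values of those coordinates whose range is at most $p^{\varepsilon}$. If the resulting polynomial in the other coordinates is zero, there is nothing to count. Otherwise, after clearing a fixed denominator, it has a nonzero coefficient of norm less than $p$. So it is nonzero modulo $\mathfrak P$. Each remaining coordinate lies in a given residue class with probability $O(p^{-\varepsilon})$. By the Schwartz--Zippel argument (induction on the number of variables), the polynomial vanishes modulo $\mathfrak P$ with probability $O(p^{-\varepsilon})$.
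\end{proof}

\begin{lem}\label{lem:L1}
If $m\geq3$ then, uniformly in $a\in A^+$,
$$\sum_{0\neq X\in\BB(a)}\big|q^{d-\rk_\pp X}-\one_{\rk X=d}\big|\ll q^{-\varepsilon_0}\delta_0(a).$$
\end{lem}

\begin{proof}
If $\rk_\pp X>d$, the summand is at most $1/q$. If $\rk_\pp X=d$, it is $1$ when the rank drops and $0$ otherwise, and Lemma \ref{lem:drop} applies.

Suppose $\rk_\pp X<d$, and choose an entry $X_{ij}\neq0$. The summand is at most $\kappa(X_{ij})$, computed modulo $\pp$. Since $\pp$ divides $\Nrd X_{ij}\neq0$, we have $R_{ij}\gg q^{1/\nu}$, and in particular $i\neq j$. Choose $k\notin\{i,j\}$. As $R_{ij}\leq R_{ik}R_{kj}$, one of $R_{ik}$ and $R_{kj}$ is $\gg q^{1/(2\nu)}$. The corresponding entry of $X$ is singular modulo $\pp$, so it is zero or its rank drops. By Lemma \ref{lem:drop}, it is confined to a proportion $O(q^{-\varepsilon_0})$ of its range. Sum over $X_{ij}$ by Lemma \ref{lem:avg}, and trivially over the remaining entries.
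\end{proof}

\begin{prop}\label{prop:geom2}
We have $P_{\nn,\chi}(0)=-c(\phi)N^\theta\log N+O(N^\theta)$, where $c(\phi)=0$ unless $m=2$ and $\chi=*$. In that case $c(\phi)\geq0$ whenever $\phi\geq0$.
\end{prop}

\begin{proof}
First exclude the case $m=2$, $\chi=*$. For large $q$, the $\pp$-components of all $c\in C$, and of all $\gamma$ contributing at $ac$, lie in $\K_\pp$. So the term of $\gamma$ in $k_{\nn,\chi}(ac)$ is its term in $k_{\oo,\chi}(ac)$ times a weight $W(\gamma)$. This weight is $\Theta_\nn$ (if $\chi=*$) or $\Theta'_\nn$ (if $\chi=1$), evaluated at $\gamma$ modulo $\nn$. We claim that
\begin{equation}\label{eq:claim}
\sum_\gamma|N^{-\theta}W(\gamma)-W_\infty(\gamma)|\ll q^{-\varepsilon_0}\delta_0(a)
\end{equation}
for a class function $W_\infty$ that is independent of $\pp$, and is invariant under $F^\times$ if $\chi=1$.

If $m\geq3$ and $\chi=*$, then $W(\gamma)=q^{n-\rk_\pp(\gamma-1)}-1$. By \eqref{eq:box} and Lemma \ref{lem:L1}, the claim holds with $W_\infty(\gamma)=\one_{\rk(\gamma-1)=d}$.

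If $m\geq3$ and $\chi=1$, then
$$W(\gamma)=\sum_{\lambda\in\oo/\pp}\frac{q^{n-\rk_\pp(\gamma-\lambda)}-1}{q-1}.$$
For large $q$, distinct eigenvalues of $\gamma$ have distinct reductions. Those outside $F$ have multiplicity at most $n/2<n-d$, and contribute $O(q^{\theta-1})$. Lemma \ref{lem:L1} applies to the others. So the claim holds with $W_\infty(\gamma)=\#\{\xi\in F:\rk(\gamma-\xi)=d\}$.

If $m=2$ and $\chi=1$, then $\nn=\pp^2$ and $N^\theta=q^{2d-1}$. Put $W_\infty(\gamma)=0$ if $\gamma$ has at least two eigenvalues; for such $\gamma$, Lemma \ref{lem:ss} gives $W(\gamma)\ll q^{2d-2+\epsilon}$. Put $W_\infty(\gamma)=1$ otherwise, so that $\gamma\neq1$ is unipotent. In a suitable basis of $\oo_\pp^n$ we then have $(v_1,v_2)(\gamma-1)=(0,v_1y)$ with $y\in M_d(\oo_\pp)$. Any eigenvalue modulo $\pp^2$ other than $1$ has the form $1+\varpi\lambda$ with $\lambda\in(\oo/\pp)^\times$. Its primitive eigenvectors are the $(\varpi w,v_2)$ with $wy\equiv\lambda v_2\not\equiv0$ modulo $\pp$. There are $q^{2d}-1-\Theta_\pp(\gamma)$ of them. Hence
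$$W(\gamma)=q^{2d-1}-\frac{1+\Theta_\pp(\gamma)}q+\frac{\Theta_{\pp^2}(\gamma)}{q(q-1)},$$
and \eqref{eq:claim} follows from \eqref{eq:unipavg}.

By \eqref{eq:claim} and \eqref{eq:Siegel}, there is a function $I(T)$ independent of $\pp$ such that
$$N^{-\theta}\int F(x,T)k_{\nn,\chi}(x)\,dx=I(T)+O\big(q^{-\varepsilon_0}(1+T)^{m-1}\big).$$
Take two primes with norms $q\leq q'\leq q^2$, and apply \eqref{eq:interp} to both with the same $L\asymp\log q$. The two values of $N^{-\theta}P_{\nn,\chi}(0)$ differ by $O(q^{-\varepsilon_0}(\log q)^{m-1})$. Summing along a chain of primes whose norms at least double at each step, we find that these values are bounded.

Now let $m=2$ and $\chi=*$, so that $\nn=\pp$ and $\theta=d$. We use the coarse geometric expansion \cite{Art78}. Its terms are indexed by characteristic polynomials, finitely many of which occur. They are invariant under $\K$-conjugation, so we may replace $f_{\pp,*}$ by $f=\phi\otimes\Theta_\pp$.

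If $1$ is not a root of the polynomial, the term vanishes for large $q$. If $1$ is a root of multiplicity $d$, the term involves only ad\`elic conjugates of an element $\diag(1,y)$ with $1\neq y\in D^\times$. On these, $\Theta_\pp=(q^d-1)\one_{\K^S}$ for large $q$, so the term is $O(q^d)$.

For the unipotent term put
$$Z(f,s)=\int_{D^\times(\A)}\int_\K f\left(k^{-1}\begin{pmatrix}1&y\\0&1\end{pmatrix}k\right)|\Nrd y|^s\,dk\,d^\times y .$$
This has at most a simple pole at $s=d$, with nonnegative residue if $f\geq0$. Every unipotent element other than $1$ lies in a unique proper $F$-parabolic subgroup. Unfolding and applying Tate's argument, exactly as for $\GL_2$ (see \cite{Art74} and \cite[\S6]{GJ79}), shows that the unipotent term is
$$Vf(1)+c_1\operatorname*{f.p.}_{s=d}Z(f,s)+c_2\operatorname*{Res}_{s=d}Z(f,s),\qquad c_1>0,$$
where f.p.\ denotes the constant term of the Laurent expansion.

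For $y\in M_d(\oo_\pp)$, the value of $\Theta_\pp$ on the matrix above is
$$q^d\kappa(y)-1=q^d-1+q^d(q-1)\sum_{\mathcal L}\one_{\mathcal Ly=0},$$
where $\mathcal L$ runs over the lines in $(\oo/\pp)^d$. Each set $\{y:\mathcal Ly=0\}$ has the form $gM_d(\oo_\pp)$ with $|\det g|=q^{-1}$. Therefore
$$Z(f,s)=(q^d-1)(1+q^{d-s})Z(f_{\oo,*},s).$$
Its constant term at $s=d$ is $-q^d\log q\cdot\operatorname*{Res}_{s=d}Z(f_{\oo,*},s)+O(q^d)$, and its residue is $O(q^d)$.
\end{proof}

\subsection{The Eisenstein series}
Consider the $\sigma$ with $I(\sigma)^{\TT,\nn}\neq0$ and, if $\chi=1$, with $\prod\omega_i=1$. Call such a $\sigma$ \emph{principal} if $M$ is maximal and
\begin{itemize}
\item in the case $\nn=\pp$: a factor $\sigma_i$ with $n_i=n-d$ is ramified at $\pp$;
\item in the case $\nn=\pp^2$: the character $\omega_1/\omega_2=\omega_1^2$ is ramified at $\pp$.
\end{itemize}
By Lemmas \ref{lem:Mackey} and \ref{lem:nongen}, a factor of a principal $\sigma$ that is ramified at $\pp$ is generic of conductor $\pp$ away from $S$. If $\nn=\pp$, the other factor is unramified outside $S$. In all cases $I(\sigma^S)^{K_n(\nn)}$ is a line.

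We now go back to the terms of \eqref{eq:SigmaM}. If $\nn=\pp$, the $\sigma$ unramified at $\pp$ contribute $O(1)$ to $\Sigma_M$. Those with $\sigma_i$ ramified contribute $O(q^{n_i})$ if $\chi=*$ and $O(q^{n_i-1})$ if $\chi=1$. If $\nn=\pp^2$, each choice of $\omega_1$ on $\oo_\pp^\times$ contributes $O(q^{2d-2})$. There are $O(q)$ choices, of which two are not principal. By \eqref{eq:JM}, we conclude that the non-principal $\sigma$ contribute $O(N^\theta)$ to \eqref{eq:E2}, and that
\begin{equation}\label{eq:principal}
\sum_{\sigma\text{ principal}}\Lambda(\sigma)^{-B'}\dim I(\sigma)^{\TT,\nn}\ll N^\theta .
\end{equation}
Together with \eqref{eq:JM} and Proposition \ref{prop:geom2}, this proves the bound $E(\nn,\chi,\phi)\ll N^\theta\log N$ in Theorem \ref{Thm3}(1).

For the lower bound we need the intertwining operator itself. Let $I(\sigma,s)$ be induced from $\sigma_1|\Nrd|^{s_1}\otimes\sigma_2|\Nrd|^{s_2}$, where $s_1-s_2=s$ and $n_1s_1+n_2s_2=0$. We realize these representations on one space by restriction to $\K$.

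\begin{lem}\label{lem:local}
Let $\sigma$ be principal. The standard intertwining operator at $\pp$ acts between the lines of $K_n(\nn)$-fixed vectors by the scalar
$$c\,q^{-es}\frac{L(s,\sigma_{1,\pp}\times\tilde\sigma_{2,\pp})}{L(1+s,\sigma_{1,\pp}\times\tilde\sigma_{2,\pp})},\qquad c\neq0,\quad e\in\Z_{\geq0}.$$
\end{lem}

\begin{proof}
Each $\sigma_{i,\pp}$ embeds in a product of unramified characters and at most one further factor. That factor is a character of conductor exponent $1$ or an unramified twist of $\St_2$. The operator is a composite of operators exchanging a factor $\delta$ of $\sigma_{1,\pp}$ with an adjacent factor $\delta'$ of $\sigma_{2,\pp}$, and the $L$-factor is the corresponding product. By the naturality in Lemma \ref{lem:Mackey}, it suffices to prove the formula for $\delta\times\delta'$, on its line of fixed vectors of level $\pp^{c(\delta)+c(\delta')}$. After translating $s$, we may assume that $\delta$ and $\delta'$ are unitary.

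If both are unramified characters, this is the Gindikin--Karpelevich formula. Otherwise they are two characters with ramified quotient, or an unramified character and a twist of $\St_2$. Let $r$ be the scalar divided by the quotient of $L$-factors. It is a rational function of $z=q^{-s}$. The intertwining integral is a power series in $z$ converging for $|z|<1$, and the $L$-factors have no poles there. So $r$ is holomorphic on the open unit disc. By \cite{Sha84}, $|r|$ is a nonzero constant on the unit circle.

For $0<|z|<1$, the kernel of the operator is the maximal proper submodule of a standard module. It is zero, except at the reducibility point of the second case. There it is an unramified twist of $\St_3$, which has conductor exponent $2$ and so does not contain our line. Thus $r$ has no zeros with $0<|z|<1$. It follows that $r=cz^e$ with $e\geq0$.
\end{proof}

From now on let $\phi=h*h^*$ as in Theorem \ref{Thm3}(1), so that $\phi\geq0$ and $\TT$ is the trivial type. Put $h_\sigma(t)=\tr I(\sigma_S,it,\phi)$. This function is entire and nonnegative on $\R$. For every $B$, it is $O(\Lambda(\sigma)^{-B}(1+|t|)^{-B})$ in the strip $|\operatorname{Im}t|\leq2$.

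\begin{lem}\label{lem:Eis}
There is $c>0$ such that, for every principal $\sigma$,
$$J_{M,\sigma}(f_{\nn,\chi})\geq c\log q\int_\R h_\sigma(t)\,dt-O(\Lambda(\sigma)^{-B'}).$$
\end{lem}

\begin{proof}
The global intertwining operator acts between the lines of $\K_SK_n(\nn)$-fixed vectors by a scalar $\mathcal M(s)$, of constant modulus on $i\R$. Since $\sigma_1\not\cong\sigma_2$, the spectral expansion gives
$$J_{M,\sigma}(f_{\nn,\chi})=-c_M\int_\R\frac{\mathcal M'}{\mathcal M}(it)h_\sigma(t)\,dt,\qquad c_M>0 .$$

Let $\Sp(\Pi_i,k_i)$ be the transfer of $\sigma_i$. At least one $k_i$ equals $1$. Put $u=(k_1+k_2)/2\geq1$ and $L(s)=L(s,\Pi_1\times\tilde\Pi_2)$. Looking at $\pp$, we see that $\Pi_1$ is not a twist of $\Pi_2$ by any $|\det|^{it}$. So the completed function $L(s)$ is entire of order one and has no zeros in $\re s\geq1$. It satisfies $L(s)=c'Q^{-s}\tilde L(1-s)$, where $\tilde L(s)=\overline{L(\bar s)}$. For these facts see \cite{JPSS83,MW89,Sha81,RS96}. We have $Q\geq q$, because the pair is ramified at $\pp$.

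By Lemma \ref{lem:local} and the Gindikin--Karpelevich formula, the factors of $\mathcal M(s)$ outside $S$ telescope to a constant times $q^{-es}L^S(s+1-u)/L^S(s+u)$. The functional equation turns this into
$$\mathcal M(s)=(q^eQ)^{-s}\,\frac{\tilde L^S(u-s)}{L^S(u+s)}\,\mathcal G(s).$$
Here $\mathcal G$ collects a constant, the Gindikin--Karpelevich factors at $S$, and the $L$-factors at $S$. Hence
$$-\frac{\mathcal M'}{\mathcal M}(it)=\log(q^eQ)+2\re\frac{(L^S)'}{L^S}(u+it)-\re\frac{\mathcal G'}{\mathcal G}(it).$$
The first term is at least $\log q$.

To integrate the second term against $h_\sigma$, move the contour from $\re s=u$ to $\re s=u+2$. No zero or pole is crossed. The shift is permitted because $L$ has order one, so that its logarithmic derivative is polynomially bounded on a sequence of horizontal segments. On the new line $(L^S)'/L^S$ is bounded independently of $\sigma$. The integral is therefore $O(\Lambda(\sigma)^{-B'})$.

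Up to a constant, $\mathcal G$ is a product of boundedly many factors $(1-\alpha q_v^{\pm s})^{\pm1}$ with $v\in S$, and $\Gamma(\beta s+\mu)^{\pm1}$. Here $\beta$ lies in a fixed finite set of nonzero reals, $\re\mu$ is bounded below, and $\mu\ll\Lambda(\sigma)$, since the transfer preserves infinitesimal characters. As $s$ runs from $it$ to $i(t+1)$, the argument of each factor has variation $O(\log(2+|t|+\Lambda(\sigma)))$. So the third term also contributes $O(\Lambda(\sigma)^{-B'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}(1)]
The upper bound was proved above. For the other bound, by \eqref{eq:E2}, Proposition \ref{prop:geom2}, \eqref{eq:principal} and Lemma \ref{lem:Eis}, it suffices to find $\gg N^\theta$ principal $\sigma$ with $\int h_\sigma\gg1$.

Take $M=\GL_{m-1}(D)\times\GL_1(D)$. Let $\sigma^0$ be the spherical tempered representation of $\GL_{m-1}(D)(F_S)^1$ with parameter zero. Let $\mathcal U$ be a small ball about $\sigma^0$ in the spherical tempered dual. The number $h_\sigma(t)$ is the squared modulus of the integral of $h$ against a zonal spherical function, and zonal spherical functions with real parameter are positive. By continuity, $\int h_\sigma\gg1$ whenever $\sigma_{1,S}\in\mathcal U$ and either $\sigma_2$ is trivial or $\tilde\sigma_{2,S}\in\mathcal U$.

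Apply Theorem \ref{Thm1} to $\GL_{m-1}(D)$; if $n-d=1$, use Poisson summation on $F^\times\backslash\A^1$ instead. We get $\gg q^{n-d}$ representations $\sigma_1$ of conductor $\pp$ with $\sigma_{1,S}\in\mathcal U$. If $m\geq3$, we also get $\gg q^{n-d-1}$ such $\sigma_1$ with trivial central character. Taking $\sigma_2$ trivial settles the cases with $\nn=\pp$.

Finally let $m=2$ and $\nn=\pp^2$. By \eqref{eq:chars}, the $\gg q^d$ representations just found have $O(q)$ distinct central characters. By the Cauchy--Schwarz inequality, $\gg q^{2d-1}$ pairs $(\sigma_1,\sigma_1')$ of them share a central character. All but $O(q^{2d-2})$ of the representations $\sigma_1\otimes\tilde\sigma_1'$ are principal.
\end{proof}

\subsection{Division algebras}\label{sec:m1}

\begin{proof}[Proof of Theorem \ref{Thm3}(2)]
Here $J=\tr R_{\disc}$ and $\psi^{\new}_\chi(\pp)=\psi_\chi(\pp)-n$. Lemma \ref{lem:nongen} gives
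$$E(\pp,\chi,\phi)=\int k_{\pp,\chi}(x)\,dx+E_0,\qquad E_0=nV\mupl_\chi(\wh\phi)-\sum_\pi\frac n{k(\pi)}\wh\phi(\pi_S).$$
The sum runs over the $\pi$ unramified outside $S$ with central character $\chi$, so $E_0$ is independent of $\pp$.

Let $\chi=*$. The integral vanishes for large $q$. Choose $\phi$ with $\phi(-g)=-\phi(g)$ and $\phi(1)\neq0$. The element $-1$ acts trivially on $\pi_S$ for each $\pi$ in the sum, so $\wh\phi(\pi_S)=0$. Thus $E(\pp,*,\phi)=nV\phi(1)\neq0$ for large $q$.

Let $\chi=1$. By the Albert--Brauer--Hasse--Noether theorem, $D$ is cyclic. So it contains a cyclic extension $F(\gamma_0)/F$ of degree $\ell$. Assume that $S$ is large enough that $\gamma_0\in\K^S$, and choose $\phi\geq0$ with $\phi(\gamma_0)>0$. For large $q$,
$$\int k_{\pp,1}(x)\,dx=\sum_\gamma c_\gamma\,a_\gamma(\pp)\,\frac{q^{n/[F(\gamma):F]}-1}{q-1}.$$
Here $\gamma$ runs over a fixed finite set of nontrivial conjugacy classes in $D^\times/F^\times$. The number $c_\gamma\geq0$ is the contribution of the class to $\int k_{\oo,1}$, and $c_{\gamma_0}>0$. The number $a_\gamma(\pp)$ counts the roots in $\oo/\pp$ of the minimal polynomial of $\gamma$.

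If $n>\ell$, then $E(\pp,1,\phi)\gg q^{n/\ell-1}$ for large primes that split in $F(\gamma_0)$. If $n=\ell$, the value of $E$ at a large prime that splits completely in every $F(\gamma)$ exceeds its value at a large prime inert in $F(\gamma_0)$ by at least $\ell c_{\gamma_0}$. By Chebotarev's theorem there are infinitely many primes of each kind, so $E(\pp,1,\phi)$ does not tend to zero.
\end{proof}

\begin{thebibliography}{JPSS83}

\bibitem[Art74]{Art74} J. Arthur, \emph{The Selberg trace formula for groups of $F$-rank one}, Ann. of Math. 100 (1974).

\bibitem[Art78]{Art78} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. 45 (1978).

\bibitem[Art85]{Art85} J. Arthur, \emph{A measure on the unipotent variety}, Canad. J. Math. 37 (1985).

\bibitem[AKY22]{AKY22} H. Atobe, S. Kondo and S. Yasuda, \emph{Local newforms for the general linear groups over a non-archimedean local field}, Forum Math. Pi 10 (2022).

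\bibitem[Bad08]{Bad08} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[BR10]{BR10} A. I. Badulescu and D. Renard, \emph{Unitary dual of $\GL(n)$ at archimedean places and global Jacquet--Langlands correspondence}, Compos. Math. 146 (2010).

\bibitem[Bin16]{Bin16} J. Binder, \emph{Refined limit multiplicity for varying conductor}, arXiv preprint (2016).

\bibitem[BM24]{BM24} F. Brumley and D. Mili\'cevi\'c, \emph{Counting cusp forms by analytic conductor}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024), 1473--1597.

\bibitem[DW78]{DW78} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).

\bibitem[FL17]{FL17} T. Finis and E. Lapid, \emph{On the analytic properties of intertwining operators I: global normalizing factors}, Bull. Iranian Math. Soc. 43 (2017); arXiv:1603.05475.

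\bibitem[FL18]{FL18} T. Finis and E. Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, Math. Z. 289 (2018); arXiv:1504.04795.

\bibitem[FL19]{FL19} T. Finis and E. Lapid, \emph{On the analytic properties of intertwining operators II: local degree bounds and limit multiplicities}, Glas. Mat. 54 (2019); arXiv:1705.08191.

\bibitem[FLM11]{FLM11} T. Finis, E. Lapid and W. M\"uller, \emph{On the spectral side of Arthur's trace formula---absolute convergence}, Ann. of Math. 174 (2011).

\bibitem[FLM15]{FLM15} T. Finis, E. Lapid and W. M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\GL(n)$ and $\mathrm{SL}(n)$}, J. Inst. Math. Jussieu 14 (2015).

\bibitem[GJ79]{GJ79} S. Gelbart and H. Jacquet, \emph{Forms of $\GL(2)$ from the analytic point of view}, Proc. Sympos. Pure Math. 33, part 1 (1979).

\bibitem[JPSS81]{JPSS81} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

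\bibitem[JPSS83]{JPSS83} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[LM14]{LM14} E. Lapid and A. M\'inguez, \emph{On a determinantal formula of Tadi\'c}, Amer. J. Math. 136 (2014).

\bibitem[Mar05]{Mar05} G. Martin, \emph{Dimensions of the spaces of cusp forms and newforms on $\Gamma_0(N)$ and $\Gamma_1(N)$}, J. Number Theory 112 (2005).

\bibitem[MW89]{MW89} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).

\bibitem[Ree91]{Ree91} M. Reeder, \emph{Old forms on $\GL_n$}, Amer. J. Math. 113 (1991).

\bibitem[Ros24]{Ros24} E. Ross, \emph{Newspaces with nebentypus: an explicit dimension formula and classification of trivial newspaces}, arXiv:2407.08881.

\bibitem[RS96]{RS96} Z. Rudnick and P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81 (1996).

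\bibitem[Sau97]{Sau97} F. Sauvageot, \emph{Principe de densit\'e pour les groupes r\'eductifs}, Compos. Math. 108 (1997).

\bibitem[Sha81]{Sha81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[Sha84]{Sha84} F. Shahidi, \emph{Fourier transforms of intertwining operators and Plancherel measures for $\GL(n)$}, Amer. J. Math. 106 (1984).

\bibitem[Tad95]{Tad95} M. Tadi\'c, \emph{On characters of irreducible unitary representations of general linear groups}, Abh. Math. Sem. Univ. Hamburg 65 (1995).

\bibitem[Tak25]{Tak25} Y. Takanashi, \emph{A note on the Sauvageot density principle}, arXiv:2503.17958.

\end{thebibliography}

\end{document}
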